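\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\tv}{\tilde v}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\lct}{\operatorname{lct}}
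\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title[Alternating functions and volumes of singularities]
{On the log canonical thresholds of alternating functions
and the volumes of klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the normalized volume of any klt singularity is
determined by the log canonical thresholds of the ideals of
alternating functions on its self-products, and that the minimizing
valuation appears as a limit shape in the Hilbert schemes of points.
The proofs use arcs, multiplier ideals and a dimension count on
Hilbert schemes. A consequence is a Gibbs type criterion for the
K-semistability of Fano cones with arbitrary Reeb vectors.
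\end{abstract}

\maketitle

\section{Introduction}

The normalized volume, introduced by C.~Li \cite{Li}, is the basic
invariant in the local theory of K-stability. Let $(X,\Delta)$ be
a complex affine klt pair of dimension $n\ge1$, with coordinate
ring $R$, and let $x\in X$ be a closed point. Then
$$\hvol(x,X,\Delta)=\inf_v A(v)^n\vol(v),$$
where $v$ runs over the real valuations centered at $x$ with finite
log discrepancy $A(v)$. The infimum is attained \cite{Blu} by
a unique valuation $v_*$ with $A(v_*)=1$ \cite{XZ}. On a Ricci-flat
K\"ahler cone, $v_*$ is given by the Reeb vector, which may be
irrational, and the normalized volume computes the volume of
the Sasaki-Einstein link \cite{MSY, LX}.

For Fano varieties, Berman \cite{Be1} proposed to study stability
through configurations of many points. His Gibbs stability is defined
by the log canonical thresholds of Slater determinants on large
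self-products. Fujita and Odaka \cite{FO} bounded these thresholds
from above by testing them on product valuations. The hard direction
is to show that no other valuation on the product does substantially
better. Berman formulated this as the {\it restriction hypothesis}
in \cite[Sect.~5]{Be2}.

We consider the corresponding question for singularities. In general
there is no grading or polarization from which to select
a determinant, so we use all of them. For $N\ge2$, let
\begin{equation}\label{def_J}
J_N=\big(\det(f_i(x_j))_{1\le i,j\le N}\ :\ f_1,\dots,f_N\in R\big)
\subset R^{\otimes N}
\end{equation}
be the ideal generated by the alternating functions on $X^N$. It is
the base ideal, in Pl\"ucker coordinates, of the rational map
$X^N\dashrightarrow\Hilb^N(X)$. Put
\begin{equation}\label{def_c}
c_N=\lct_{(x,\dots,x)}\Big(X^N,\sum_j{\rm pr}_j^*\Delta;\,J_N\Big).
\end{equation}

\begin{problem}\label{problem}
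Do product valuations compute $c_N$ asymptotically? Can
$\hvol(x,X,\Delta)$ and $v_*$ be recovered from the ideals $J_N$?
\end{problem}

This is the local counterpart of Berman's hypothesis, although we have
not seen it printed in this form. We answer both questions for every
klt singularity.

\begin{theorem}\label{thm_volume}
For every klt singularity $x\in(X,\Delta)$ of dimension $n$,
$$\hvol(x,X,\Delta)=n!\Big(\frac{n}{n+1}\Big)^n
\lim_{N\to\infty}N\,c_N^{\,n}.$$
\end{theorem}

In fact product valuations compute $c_N$ with relative error
$O(N^{-1/(2n+3)})$ (see Theorem~\ref{thm_rate}). To state the second
result, put $\fa_y(v)=\{f: v(f)\ge y\}$ and
\begin{equation}\label{def_u}
u_N=\Big(\frac{n!\,N}{\hvol(x,X,\Delta)}\Big)^{1/n},\qquad
B_N=\Spec R/\fa_{u_N}(v_*).
\end{equation}
The scheme $B_N$ has length $N+o(N)$. A valuation on $X^N$ centered at
$(x,\dots,x)$ has a center in $\Hilb^N(X)$, which is a projective
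variety parametrizing subschemes supported at $x$.

\begin{theorem}\label{thm_shape}
Let $w_N$ be divisorial valuations on $X^N$ centered at $(x,\dots,x)$
such that $A(w_N)/w_N(J_N)=(1+o(1))\,c_N$. Let $Z_N\subset X$ be any
subscheme belonging to the center of $w_N$ in $\Hilb^N(X)$. Then
$${\rm length}(Z_N\cap B_N)=N-o(N).$$
\end{theorem}

Such valuations always exist, and the schemes $Z_N$ determine $v_*$
by an explicit formula (see Corollary~\ref{cor_recover}).

The closest earlier formulas for the normalized volume are those of
Liu \cite{Liu} and Blum-Liu \cite{BL}. They involve an infimum over
all ideals in a large family, whereas Theorem~\ref{thm_volume} involves
one explicit ideal for each $N$. Point processes attached to
a Calabi-Yau cone with a given Reeb vector were studied by Berman,
Collins and Persson \cite{BCP}, and Gibbs stability in the presence of
automorphisms was studied in \cite{ABS}. For a smooth surface, $J_N$
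is the ideal of the big diagonal \cite{Hai}, and Scala \cite{Sca}
bounded $c_N$ from above by means of the small diagonal. His bound is
asymptotically sharp by Corollary~\ref{cor_smooth}.

\begin{corollary}\label{cor_cone}
Let $(X,\Delta,\xi)$ be a log Fano cone with vertex $x$ and
an arbitrary Reeb vector $\xi$. Let $\lambda_1\le\lambda_2\le\cdots$
be the weights of $\xi$ on $R$, with multiplicities. Then
$(X,\Delta,\xi)$ is K-semistable if and only if
$$\lim_{N\to\infty}
\frac{c_N\,(\lambda_1+\dots+\lambda_N)}{N\,A(\xi)}=1.$$
\end{corollary}

The proof reduces the problem for $N$ points to a problem for one
point. A divisorial valuation $w$ on $X^N$ is represented by $N$
arcs. Their graphs form a curve in $X\times\A^1$ with
$\delta$-invariant $w(J_N)$, and we encode this curve by an ideal $I$
of finite colength. Using a multiplier ideal with a small exponent,
we enlarge $I$ to an ideal $I_0$ which has nearly the same orders of
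vanishing but lies in a part of the Hilbert scheme of small dimension.
Fixing $I_0$ therefore has little effect on codimensions in the space
of arcs. We then pass from $I_0$ back to $I$ by imposing the arcs one
at a time. Each step is controlled by one valuation on $X$.

The approximation by multiplier ideals is due to Demailly \cite{Dem},
with an algebraic version in \cite{ELS}. Conditioning on an object of
low complexity is a familiar device for mean field estimates in
probability (see \cite{CD}). The convexity argument for
Theorem~\ref{thm_shape} is modeled on the uniqueness proof of Xu and
Zhuang \cite{XZ}.

Our results are local and algebraic. We do not treat the projective
conjectures of \cite{Be1, Be2} or the convergence of measures proposed
in \cite{BCP}. We also do not know whether, for an isolated singular
point, the restrictions of $w_N$ to the factors of $X^N$ converge to
$v_*$ after rescaling.

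Here is the plan of the paper. Sect.~\ref{sect_vol} collects facts on
normalized volumes and treats product valuations.
Sect.~\ref{sect_arcs} translates valuations on $X^N$ into arcs and
ideals, and Sect.~\ref{sect_approx} constructs the approximating
ideals. The reduction to one point and Theorem~\ref{thm_volume} are
proved in Sect.~\ref{sect_red}, and Theorem~\ref{thm_shape} in
Sect.~\ref{sect_shape}. Sect.~\ref{sect_torus} deals with
singularities carrying a torus action.

\section{\bf Normalized volumes and product valuations}
\label{sect_vol}

In this section we state the results on normalized volumes that we
need, and compute the contribution of product valuations.

Let $\fm\subset R$ be the ideal of $x$. For an ideal $\fq$ of finite
colength supported at one point, $\ell(\fq)$ denotes its colength and
$e(\fq)$ its multiplicity. Thus
$\vol(v)=\lim_{y\to\infty}n!\,\ell(\fa_y(v))/y^n$. A {\it divisorial}
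valuation is a positive multiple of some $\ord_E$. Log discrepancies,
thresholds and multiplier ideals on $X$, $X\times\A^1$ and $X^N$ are
taken with respect to the boundaries induced by $\Delta$. We write
$$\nu=\hvol(x,X,\Delta)/n!,\qquad\text{so that}\quad \nu u_N^n=N.$$
The following facts are known.

\begin{enumerate}
\item[(i)] We have $\nu>0$, and there is $C_0>0$ such that
$v(f)\le C_0A(v)\ord_{\fm}(f)$ for all $f\in R$ and all $v$ centered
at $x$ \cite{Li, BL}.

\item[(ii)] We have $n!\,\nu=\inf_\fq\lct(\fq)^ne(\fq)$, the infimum
being taken over the $\fm$-primary ideals \cite[Theorem~27]{Liu}.

\item[(iii)] Given $\theta,\epsilon\in(0,1)$, for all large $r$ and
all ideals $\fm^r\subset\fq\subset\fm^{\lceil\theta r\rceil}$ we have
$n!\,\ell(\fq)\ge(1-\epsilon)e(\fq)$ \cite[Lemma~13]{BL}.

\item[(iv)] For a graded sequence of $\fm$-primary ideals, put
$\lct(\fa_\bullet)=\sup_r r\lct(\fa_r)$. If $\fa_\bullet,\fb_\bullet$
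are two such sequences and $\fc_r=\sum_{i=0}^r\fa_i\cap\fb_{r-i}$,
then $\lct(\fc_\bullet)\le\lct(\fa_\bullet)+\lct(\fb_\bullet)$
\cite[Theorem~3.11]{XZ}.
\end{enumerate}

\begin{lemma}\label{lem_colength}
For every $\epsilon\in(0,1)$ there is $y_0$ such that
$\ell(\fq)\ge(1-\epsilon)\nu y^n$ whenever $y\ge y_0$ and $\fq$ is
an $\fm$-primary ideal with $\lct(\fq)\le1/y$. In particular, this
applies to $\fq=\fa_y(v)$ for every $v$ centered at $x$ with $A(v)=1$.
\end{lemma}
\begin{proof}
If $v$ computes $\lct(\fq)$ and $A(v)=1$, then $\fq\subset\fa_y(v)$.
So we may assume $\fq=\fa_y(v)$. Put $a=v(\fm)$ and choose $z\in\fm$
with $v(z)=a$. Since $(\fa_y(v):z)=\fa_{y-a}(v)$, we have
$$\ell(\fa_y(v))=\ell(\fa_{y-a}(v))+\ell(\fa_y(v)+(z)).$$
Iterate this as long as the index is at least $y/2$. By (i),
$\fa_{y/2}(v)\subset\fm^r$ with $r=\lceil y/2C_0\rceil$. The local
ring of $R/(z)$ at $x$ has dimension $n-1$, so
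$\ell(\fm^r+(z))\ge r^{n-1}/(n-1)!$. Hence
$$\ell(\fq)\ge\frac{y}{2a}\cdot\frac{r^{n-1}}{(n-1)!}
\ge\frac{c\,y^n}{a}$$
with $c>0$ independent of $v$ and $y$. This settles the case
$a\le a_0:=c/\nu$.

If $a>a_0$, then
$\fm^{\lceil y/a_0\rceil}\subset\fq\subset\fm^{\lceil y/C_0\rceil}$.
For large $y$, (iii) and (ii) give
$n!\,\ell(\fq)\ge(1-\epsilon)e(\fq)\ge(1-\epsilon)n!\,\nu y^n$.
\end{proof}

\begin{definition}\label{def_sigma}
For a valuation $v$ centered at $x$, let
$$S_N(v)=\int_0^\infty\big(N-\ell(\fa_y(v))\big)_+\,dy.$$
This is the sum of the first $N$ jumping numbers of the filtration
$\fa_y(v)$, counted with multiplicities. Let $\sigma_N$ be the
supremum of $S_N(v)/(N A(v))$ over the divisorial valuations centered
at $x$.
\end{definition}

For a fixed $v$ with $A(v)<\infty$, the definition of $\vol(v)$ gives
\begin{equation}\label{S_asymp}
\frac{S_N(v)}{N A(v)}\sim\frac{n}{n+1}
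\Big(\frac{n!\,N}{A(v)^n\vol(v)}\Big)^{1/n}.
\end{equation}

\begin{lemma}\label{lem_sigma}
We have $\sigma_N\sim\dfrac{n}{n+1}\,u_N$.
\end{lemma}
\begin{proof}
If $A(v)=1$, then Lemma~\ref{lem_colength} gives
$$S_N(v)\le Ny_0+\int_0^\infty\big(N-(1-\epsilon)\nu y^n\big)_+dy
=Ny_0+\frac{n}{n+1}\cdot\frac{Nu_N}{(1-\epsilon)^{1/n}}.$$
This proves the upper bound. A divisorial valuation $v$ computing
$\lct(\fq)$ satisfies $\fq^r\subset\fa_{rv(\fq)}(v)$ for all $r$, so
$A(v)^n\vol(v)\le\lct(\fq)^ne(\fq)$. The lower bound now follows from
(ii) and (\ref{S_asymp}).
\end{proof}

Next, note that
\begin{equation}\label{c_inf}
c_N=\inf_w\frac{A(w)}{w(J_N)},
\end{equation}
where $w$ runs over the divisorial valuations centered at
$(x,\dots,x)$. Indeed, on a log resolution take a divisor computing
$c_N$ and a closed point of it lying over $(x,\dots,x)$. Then use the
monomial valuations at this point with weights
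$(1,\epsilon,\dots,\epsilon)$, for rational $\epsilon\to0$.

The following is the local version of the estimate in \cite{FO}.

\begin{lemma}\label{lem_product}
We have $\sigma_N\le1/c_N$.
\end{lemma}
\begin{proof}
Let $v=\ord_E$ be centered at $x$, with $E$ a prime divisor on
a smooth model $Y$ of $X$. Let $w$ be the order of vanishing along
$E^N\subset Y^N$. Then $A(w)=NA(v)$. An $N$-dimensional subspace of
$R$ meets $\fa_y(v)$ in dimension at least $N-\ell(\fa_y(v))$. So it
has a basis $f_1,\dots,f_N$ with $\sum_iv(f_i)\ge S_N(v)$. Expanding
the determinants in (\ref{def_J}), we get $w(J_N)\ge S_N(v)$.
\end{proof}

\begin{remark}\label{rmk_field}
We will extend scalars to algebraically closed fields $F\supset\C$ of
at most countable transcendence degree. The triple $(X,\Delta,x)$ is
defined over a countable algebraically closed subfield of $\C$, and
$F\cong\C$ over that subfield. So $(X_F,\Delta_F,x)$ is isomorphic to
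$(X,\Delta,x)$ as an abstract scheme with a divisor and a point. In
particular, the numbers $\nu$ and $\sigma_N$ and the constant $y_0$
are the same over $F$ as over $\C$.
\end{remark}

\section{\bf Arcs and the curves they span}
\label{sect_arcs}

We now attach to a valuation on $X^N$ an ideal on $X\times\A^1$, and
prove the estimate needed for a single arc.

Let $W$ be a smooth complex variety, and let $\gamma$ be an arc on $W$
with coefficients in an extension of $F$. Write $\gamma_r$ for its
$r$-jet, and put
\begin{equation}\label{def_codim}
\codim(\gamma/F)=\lim_{r\to\infty}
\big((r+1)\dim W-\trdeg F(\gamma_r)/F\big).
\end{equation}
The sequence is nondecreasing, since each further order adds $\dim W$
coordinates. If the limit is finite, then $\gamma$ is a generic point
of an irreducible closed cylinder of that codimension in the arc space
of $W_F$. We use the following results of \cite{ELM} (see also
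\cite{dFEI}), where $A_W$ is the log discrepancy without boundary.

\begin{enumerate}
\item[{\bf (A)}] If $\codim(\gamma/F)<\infty$ and $\gamma(0)$ is not
the generic point of $W_F$, then $\ord_\gamma$ is a divisorial
valuation on $W_F$, and $A_W(\ord_\gamma)\le\codim(\gamma/F)$.

\item[{\bf (B)}] Every integer-valued divisorial valuation $w$ on $W$
equals $\ord_\gamma$ for an arc $\gamma$ with
$\codim(\gamma/\C)=A_W(w)$.
\end{enumerate}

Fix a log resolution $\pi\colon Y\to X$, and write
$K_Y+\Gamma=\pi^*(K_X+\Delta)$.

\begin{lemma}\label{lem_graph}
Let $\gamma$ be an arc on $Y$ with $\pi\gamma(0)=x$ and
$\codim(\gamma/F)<\infty$. Then
$$\tv(f)=\ord_tf(\pi\gamma(t),t),\qquad f\in R_F[t],$$
is a divisorial valuation on $X_F\times\A^1$ centered at $(x,0)$. It
satisfies $\tv(t)=1$ and
$$A(\tv)-1\le\codim(\gamma/F)-\ord_\gamma(\Gamma).$$
\end{lemma}
\begin{proof}
Let $\vartheta=\vartheta_1t+\vartheta_2t^2+\cdots$, where the
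$\vartheta_i$ are new independent variables. Consider the arc
$\gamma'=(\gamma\circ\vartheta,\vartheta)$ on $Y\times\A^1$. The
substitution $t\mapsto\vartheta$ is invertible, so
$F(\gamma'_r)=F(\gamma_r,\vartheta_1,\dots,\vartheta_r)$ and
$\ord_{\gamma'}=\tv$. Hence $\codim(\gamma'/F)=\codim(\gamma/F)+1$.
Now apply {\bf (A)} and the equality
$A(\tv)=A_{Y\times\A^1}(\tv)-\ord_\gamma(\Gamma)$.
\end{proof}

\begin{lemma}\label{lem_one}
Let $\tv$ be as in Lemma~\ref{lem_graph}, and let $s\ge0$ be
an integer. There is a divisorial valuation $v$ on $X_F$ centered at
$x$ such that $A(v)=A(\tv)-1$, the image of $\fa_s(\tv)$ modulo $t$
lies in $\fa_s(v)$, and
$$\ell(\fa_s(\tv))\ge\int_0^s\ell(\fa_y(v))\,dy.$$
\end{lemma}
\begin{proof}
Put $\alpha=A(\tv)-1$. For $i\ge1$, let $\fq_i\subset R_F$ be the
image of $\fa_i(\tv)$ modulo $t$. These ideals form a graded sequence
of $\fm$-primary ideals. If $c<\lct(\fq_i)$, then
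$$\big(X_F\times\A^1,\ \Delta\times\A^1+X_F\times\{0\},\
\fa_i(\tv)^c\big)$$
is plt near $X_F\times\{0\}$ by inversion of adjunction
\cite[Theorem~5.50]{KM}. Testing on $\tv$ gives $ci\le\alpha$. Thus
$\alpha>0$ and $\lct(\fq_i)\le\alpha/i$.

Let $v$ be a divisorial valuation computing $\lct(\fq_{s!})$, scaled
so that $A(v)=\alpha$. Then $v(\fq_{s!})\ge s!$. For $1\le i\le s$ we
have $\fq_i^{s!/i}\subset\fq_{s!}$, and so $\fq_i\subset\fa_i(v)$.
Finally $(\fa_i(\tv):t)=\fa_{i-1}(\tv)$, whence
$$\ell(\fa_s(\tv))=\sum_{i=1}^s\ell(\fq_i)
\ge\sum_{i=1}^s\ell(\fa_i(v))\ge\int_0^s\ell(\fa_y(v))\,dy.$$
\end{proof}

Now let $w$ be an integer-valued divisorial valuation on $X^N$
centered at $(x,\dots,x)$, and put $\delta=w(J_N)\ge1$. Applying
{\bf (B)} to $Y^N$, we obtain an $N$-tuple
$\gamma=(\gamma^1,\dots,\gamma^N)$ of arcs on $Y$ with
$\ord_\gamma=w$ and
\begin{equation}\label{A_codim}
A(w)=\codim(\gamma/\C)-\sum_j\ord_{\gamma^j}(\Gamma).
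\end{equation}
Let $\Omega$ be an algebraic closure of the field generated over $\C$
by the coefficients of $\gamma$. Put $P=R_\Omega[t]$ and
$\fn=(\fm,t)\subset P$. Define
$$\ev_j\colon P\to\Omega[[t]],\qquad
\ev_j(f)=f(\pi\gamma^j(t),t).$$
Let $\Lambda\subset\Omega[[t]]^N$ be the $\Omega[[t]]$-span of the
image of $\ev=(\ev_1,\dots,\ev_N)$. It is the ring of the curve formed
by the graphs of the arcs. The index of a lattice is the least order
of a maximal minor of its generators. So $\Omega[[t]]^N/\Lambda$ has
length $\delta$, and is killed by $t^\delta$.

\begin{definition}\label{def_I}
Put $\tau=\delta+1$, and define
$$I=\{f\in P:\ \ord_t\ev_j(f)\ge\tau\text{ for all }j\},\qquad
\fz=\ker(R_\Omega\to\Lambda/t\Lambda).$$
\end{definition}

The ideal $I$ is $\fn$-primary, and
$P/I=\Lambda/t^\tau\Omega[[t]]^N$. Hence
\begin{equation}\label{length_I}
\ell(I)=N\tau-\delta\le2N\delta.
\end{equation}
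The ideal $\fz$ defines the flat limit of the $N$ points
$\pi\gamma^j(t)$ at $t=0$. So it is a generic point of the center of
$w$ in $\Hilb^N(X)$. If $f\in\fz$, then $\ev(f)\in t\Lambda$, and
$f-th\in I$ for some $h\in P$. Therefore
\begin{equation}\label{z_in_I}
\fz\subset(I+tP)/tP.
\end{equation}

\section{\bf Ideals with few moduli}
\label{sect_approx}

In this section we approximate an ideal of $P$ by one that depends on
few parameters. An ideal of $P$ is {\it defined over} a subfield
$F\subset\Omega$ if it is generated by elements of $R_F[t]$.

\begin{definition}\label{def_approx}
Let $\fa\subset P$ be an ideal containing a power of $\fn$, and let
$b,d\ge0$. An ideal $\fa'\supset\fa$ is a {\it $(b,d)$-approximation}
of $\fa$ if
\begin{enumerate}
\item[(i)] $v(\fa)\le v(\fa')+b\,A(v)$ for every divisorial valuation
$v$ on $X_\Omega\times\A^1$;
\item[(ii)] $\fa'$ is defined over an algebraically closed field of
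transcendence degree at most $d$ over $\C$.
\end{enumerate}
\end{definition}

Recall that the multiplier ideal $\cJ(\fa^c)$ consists of the
functions $f$ such that $v(f)>c\,v(\fa)-A(v)$ for all divisorial $v$.
On a klt pair, $\fa\subset\cJ(\fa^c)$ for $c\le1$. On a smooth variety
without boundary, $\cJ(\fa^{c+c'})\subset\cJ(\fa^c)\cJ(\fa^{c'})$
\cite{DEL}. For a pair $(W,D)$ with $r(K_W+D)$ Cartier, Takagi
\cite{Tak} proved that
$${\rm Jac}_W\cdot\cJ\big(\fa^{c+c'}\,\mathcal O_W(-rD)^{1/r}\big)
\subset\cJ(\fa^c)\cJ(\fa^{c'}).$$
Let $g\in R$ be the product of a nonzero element of ${\rm Jac}_X$ and
a nonzero element of $\mathcal O_X(-r\Delta)$. Then, for every nonzero
ideal $\fa\subset P$,
\begin{equation}\label{subadd}
g\cdot\cJ(\fa^{c+c'})\subset\cJ(\fa^c)\cJ(\fa^{c'}).
\end{equation}

\begin{proposition}\label{prop_approx}
There is a constant $C$, depending only on $(X,\Delta,x)$, with the
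following property. For every integer $m\ge1$, every ideal
$\fa\subset P$ containing a power of $\fn$ has a
$\big(Cm,\ Cm^{-n-1}\ell(\fa)\big)$-approximation.
\end{proposition}
\begin{proof}
Fix a finite surjection $p\colon X\to\A^n$ with $p(x)=0$. The divisor
$D=K_X+\Delta-p^*K_{\A^n}$ is the sum of $\Delta$ and the ramification
divisor, and is $\mathbb Q$-Cartier. A divisorial valuation $v$ on
$X_\Omega\times\A^1$ restricts to a divisorial valuation on
$\A^{n+1}_\Omega$ with log discrepancy $A(v)+v(D)$ (see the proof of
\cite[Proposition~5.20]{KM}). The log canonical thresholds of $D$ and
$g$ on $(X,\Delta)$ are positive. They are unchanged by extending
scalars and multiplying by $\A^1$. So there is an integer $C_1\ge1$
such that
\begin{equation}\label{C1}
A(v)+v(D)\le C_1A(v),\qquad v(g)\le C_1A(v)
\end{equation}
for all $v$. Put $M=C_1m$ and $\fb=\cJ(\fa^{1/M})$. If $\fb=P$, then
$v(\fa)<MA(v)$ for all $v$, and we take $\fa'=P$. So assume that $\fb$
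is $\fn$-primary.

We first bound $e(\fb)$. Let $\fa^\flat$ be the contraction of $\fa$
to the coordinate ring of $\A^{n+1}_\Omega$, and let $\fd$ be the
multiplier ideal of $(\fa^\flat)^{1/m}$ on $\A^{n+1}_\Omega$. By
subadditivity, $\fa^\flat\subset\fd^m$. Together with Lech's
inequality, this gives
$$m^{n+1}e(\fd)\le e(\fa^\flat)\le(n+1)!\,\ell(\fa^\flat)
\le(n+1)!\,\ell(\fa).$$
For $f\in\fd$ and every divisorial $v$ on $X_\Omega\times\A^1$, we see
from (\ref{C1}) that
$$v(f)>\frac{v(\fa^\flat)}m-C_1A(v)
\ge C_1\Big(\frac{v(\fa)}M-A(v)\Big).$$
Since also $v(f)\ge0$ and $C_1\ge1$, it follows that
$v(f)>v(\fa)/M-A(v)$. Thus $\fd P\subset\fb$, and
\begin{equation}\label{e_b}
e(\fb)\le\deg(p)\,e(\fd)\le\deg(p)\,(n+1)!\,m^{-n-1}\ell(\fa).
\end{equation}

Next, choose a reduction of $\fb P_\fn$ generated by $n+1$ elements,
and let $\fc$ be its contraction to $P$. Then
$\fc\subset\fb\subset\overline\fc$, where the bar denotes integral
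closure. Since klt singularities are Cohen-Macaulay,
$\ell(\fc)=e(\fb)$. The tangent space ${\rm Hom}(\fc,P/\fc)$ to the
Hilbert scheme of $X_\Omega\times\A^1$ therefore has dimension at most
$(n+1)e(\fb)$. Consider the image of $[\fc]$ in the Hilbert scheme of
$X\times\A^1$ over $\C$. Its closure, after extension to $\Omega$,
passes through $[\fc]$, and so has dimension at most $(n+1)e(\fb)$.
Hence $\fc$ is defined over an algebraically closed field $F$ with
\begin{equation}\label{trdeg_F}
\trdeg F/\C\le(n+1)\,e(\fb).
\end{equation}

Finally, put $\fa'=(\overline{\fc^M}:g^M)$. Integral closures and
colon ideals commute with field extensions in characteristic zero, so
$\fa'$ is defined over $F$. By (\ref{subadd}),
$$g^M\fa\subset g^M\cJ(\fa)\subset\fb^M\subset\overline{\fc^M},$$
so $\fa\subset\fa'$. Moreover, for every $v$,
$$v(\fa')+Mv(g)\ge Mv(\fc)\ge Mv(\fb)>v(\fa)-MA(v).$$
Thus $v(\fa)\le v(\fa')+(1+C_1)MA(v)$. In view of (\ref{e_b}) and
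(\ref{trdeg_F}), this proves the proposition.
\end{proof}

\section{\bf Reduction to a single point}
\label{sect_red}

We keep the notation $w,\delta,\gamma,I,\fz$ of
Sect.~\ref{sect_arcs}. The next proposition replaces $w$ by $N$
valuations on $X_\Omega$, with a loss measured by an approximation
of $I$.

\begin{proposition}\label{prop_key}
Let $I_0$ be a $(b,d)$-approximation of $I$. Then there are divisorial
valuations $v_1,\dots,v_N$ on $X_\Omega$ centered at $x$, and integers
$s_1,\dots,s_N\ge0$, such that
\begin{enumerate}
\item[(a)] $\sum_jA(v_j)\le A(w)+d$;
\item[(b)] $\delta+\ell(I_0)\le\sum_js_j+b\,(A(w)+d+N)$;
\item[(c)] $\int_0^{s_j}\ell(\fa_y(v_j))\,dy\le\ell(I_0)$ for every
$j$;
\item[(d)] $\fz\subset\fa_{s_j}(v_j)$ for every $j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $I_0$ be defined over the algebraically closed field $F_0$, with
$\trdeg F_0/\C\le d$. By (\ref{def_codim}),
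$\codim(\gamma/F_0)\le\codim(\gamma/\C)+d$. Choose $r\ge\tau$ beyond
which the sequence defining $\codim(\gamma/F_0)$ is constant. Then, in
\'etale coordinates, the coefficients of order greater than $r$ of all
the arcs are algebraically independent over $F_0(\gamma_r)$. Let $F_j$
be the algebraic closure of $F_0(\gamma^1_r,\dots,\gamma^j_r)$ in
$\Omega$. By this independence,
$$\codim(\gamma^j/F_{j-1})=(r+1)n-\trdeg F_j/F_{j-1}.$$
The sum of these numbers is $\codim(\gamma/F_0)$. Let $\tv_j$ be the
valuation on $X_{F_{j-1}}\times\A^1$ attached to $\gamma^j$ by
Lemma~\ref{lem_graph}. That lemma and (\ref{A_codim}) give
\begin{equation}\label{chain}
\sum_j\big(A(\tv_j)-1\big)\le A(w)+d.
\end{equation}

For $1\le j\le N$, put
$$I_j=\{f\in I_0:\ \ord_t\ev_i(f)\ge\tau\text{ for all }i\le j\}.$$
Then $I_0\supset I_1\supset\dots\supset I_N=I$. The ideal $I_j$ is cut
out of $I_0$ by linear conditions defined over $F_j$, so it is defined
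over $F_j$. The quotient $I_{j-1}/I_j$ is the image of $I_{j-1}$ in
$\Omega[[t]]/(t^\tau)$ under $\ev_j$. Since $I_{j-1}$ contains $t^\tau$
and has generators over $F_{j-1}$, this image has length
$\tau-\tv_j(I_{j-1})$. Summing over $j$ and using (\ref{length_I}), we
obtain
\begin{equation}\label{identity}
\delta+\ell(I_0)=\sum_j\tv_j(I_{j-1}).
\end{equation}

Now extend the divisor defining $\tv_j$ from $F_{j-1}$ to $\Omega$.
This gives a divisorial valuation $\tv_j^\Omega$ on
$X_\Omega\times\A^1$. It has the same log discrepancy as $\tv_j$, and
the same values on the ideals defined over $F_{j-1}$. (On other ideals
it need not agree with $\ord_t\ev_j$.) Put $s_j=\tv_j(I_0)$. Since
$I\subset I_{j-1}$, Definition~\ref{def_approx}~(i) yields
$$\tv_j(I_{j-1})=\tv_j^\Omega(I_{j-1})\le\tv_j^\Omega(I)
\le s_j+b\,A(\tv_j).$$
Combining this with (\ref{chain}) and (\ref{identity}) proves (b).

Let $v_j$ be given by Lemma~\ref{lem_one} for $\tv_j$ and $s_j$, and
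extend it to $\Omega$ in the same way. Then (a) is (\ref{chain}).
Since $I\subset I_0\subset\fa_{s_j}(\tv_j)\otimes\Omega$, assertions
(c) and (d) follow from Lemma~\ref{lem_one} and (\ref{z_in_I}).
\end{proof}

\begin{corollary}\label{cor_key}
Assume that $A(w)\ge N$. If $I_0$ is a $(b,d)$-approximation of $I$,
then
\begin{eqnarray}
\delta&\le&(\sigma_N+2b)\,(A(w)+d),\label{key1}\\
\ell(I_0)&\le&2\,(\sigma_{2N}+2b)\,(A(w)+d).\label{key2}
\end{eqnarray}
\end{corollary}
\begin{proof}
By (c) and Remark~\ref{rmk_field}, for every integer $L\ge1$,
$$Ls_j-\ell(I_0)\le\int_0^{s_j}\big(L-\ell(\fa_y(v_j))\big)dy
\le S_L(v_j)\le L\sigma_LA(v_j).$$
Divide by $L$, sum over $j$, and use (a) and (b). The result is
$$\delta+\Big(1-\frac NL\Big)\ell(I_0)\le(\sigma_L+2b)(A(w)+d).$$
Now take $L=N$ and $L=2N$.
\end{proof}

The bound (\ref{length_I}) is too weak for a single application of
Proposition~\ref{prop_approx} to suffice. So we apply it twice, and
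use (\ref{key2}) to improve the colength in between.

\begin{theorem}\label{thm_rate}
As $N\to\infty$,
$$\sigma_N\le\frac1{c_N}\le
\big(1+O(N^{-1/(2n+3)})\big)\,\sigma_N.$$
\end{theorem}
\begin{proof}
The first inequality is Lemma~\ref{lem_product}. For the second, let
$w$ be as in (\ref{c_inf}). After rescaling, $w$ is integer-valued and
$A(w)\ge N$. Put
$$k=N^{1/n},\qquad\eta=N^{-1/(2n+3)},\qquad m=\lceil\eta k\rceil.$$
By Lemma~\ref{lem_sigma}, $\sigma_N$ and $\sigma_{2N}$ have order $k$.
Also $m\le2\eta k$, and
\begin{equation}\label{exponents}
\frac{k}{m^{n+1}}\le\frac1{\eta^{n+1}N}\le\eta,\qquad
\frac{k^2N}{m^{2n+2}}\le\frac1{\eta^{2n+2}N}=\eta.
\end{equation}
All implied constants below depend only on $(X,\Delta,x)$.

Apply Proposition~\ref{prop_approx} to $I$. By (\ref{length_I}), we
obtain a $(Cm,d')$-approximation $I'$ with $d'=O(m^{-n-1}N\delta)$.
By (\ref{key2}),
$$\ell(I')=O\big(kA(w)+km^{-n-1}N\delta\big).$$
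Next apply Proposition~\ref{prop_approx} to $I'$, and call the result
$I''$. Adding the two inequalities of
Definition~\ref{def_approx}~(i), we see that $I''$ is
a $(b,d)$-approximation of $I$ with $b=2Cm$ and
$d=Cm^{-n-1}\ell(I')$. By (\ref{exponents}),
\begin{equation}\label{bd}
b=O(\eta k),\qquad d=O\big(\eta A(w)+\eta\delta/k\big).
\end{equation}
Now (\ref{key1}) gives
$$\delta\le\sigma_NA(w)+O\big(\eta kA(w)+\eta\delta\big).$$
For large $N$ we can absorb the last term. Thus
$w(J_N)=\delta\le(1+O(\eta))\,\sigma_NA(w)$, uniformly in $w$, and the
theorem follows from (\ref{c_inf}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_volume}]
By Theorem~\ref{thm_rate} and Lemma~\ref{lem_sigma},
$1/c_N\sim\frac n{n+1}u_N$. Now use (\ref{def_u}).
\end{proof}

\begin{corollary}\label{cor_smooth}
If $x$ is a smooth point and $\Delta=0$, then
$$c_N=\frac{n+1}{(n!\,N)^{1/n}}\big(1+O(N^{-1/(2n+3)})\big).$$
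\end{corollary}
\begin{proof}
Here $n!\,\ell(\fq)\ge n^n/\lct(\fq)^n$ for all $\fm$-primary ideals
\cite{dFEM}, and $\nu=n^n/n!$. So Lemma~\ref{lem_colength} holds with
$\epsilon=y_0=0$, and $\sigma_N\le\frac n{n+1}u_N$. The valuation
$\ord_\fm$ gives $\sigma_N\ge\frac n{n+1}u_N-O(1)$. Apply
Theorem~\ref{thm_rate}.
\end{proof}

\section{\bf Limit shapes in $\Hilb^N(X)$}
\label{sect_shape}

To prove Theorem~\ref{thm_shape}, we examine the case of near equality
in Sect.~\ref{sect_red}. The first step is to show that a valuation
which nearly attains $\sigma_N$ is close to $v_*$. When we work over
$\Omega$, the symbol $\fa_y(v_*)$ denotes the extended ideal.

\begin{lemma}\label{lem_stable}
For each $N$, let $v$ be a divisorial valuation on $X_\Omega$ centered
at $x$ with $A(v)=1$, and let $\rho>0$, where $\Omega$, $v$ and $\rho$
may depend on $N$. Assume that
\begin{equation}\label{near}
\int_0^\rho\big(N-\ell(\fa_y(v))\big)dy
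\ge\Big(\frac n{n+1}-o(1)\Big)Nu_N.
\end{equation}
Then $\ell\big(\fa_\rho(v)+\fa_{u_N}(v_*)\big)\ge N-o(N)$.
\end{lemma}
\begin{proof}
Write $u=u_N$ and $\kappa=\rho/u$. For every $\epsilon\in(0,1)$,
Lemma~\ref{lem_colength} and (\ref{near}) give
$$\kappa-(1-\epsilon)\frac{\kappa^{n+1}}{n+1}\ge\frac n{n+1}-o(1).$$
So $\kappa$ is bounded. The function $\kappa-\kappa^{n+1}/(n+1)$ on
$[0,\infty)$ attains its maximum $n/(n+1)$ only at $1$. Hence
$\rho\sim u$.

Choose $L$ with $\fm^L\subset\fa_{2\rho}(v)\cap\fa_{2\rho}(v_*)$.
Choose a basis $\{f_i\}$ of $R_\Omega/\fm^L$ compatible with the two
filtrations induced by $\fa_y(v)$ and $\fa_y(v_*)$, and let $a_i,b_i$
be the levels of $f_i$ in them. For $y\le2\rho$,
$$\#\{i:a_i<y\}=\ell(\fa_y(v)),\qquad
\#\{i:b_i<y\}=\ell(\fa_y(v_*))=\nu y^n+o(N),$$
uniformly in $y$. Integrating over $[0,\rho]$ and using (\ref{near}),
we get
\begin{equation}\label{ends}
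\sum_i(\rho-a_i)_+\le\frac{Nu}{n+1}+o(Nu),\qquad
\sum_i(\rho-b_i)_+=\frac{Nu}{n+1}+o(Nu).
\end{equation}

For an integer $1\le r\le2\rho$, let
$\fc_r=\sum_{q=0}^r\fa_q(v)\cap\fa_{r-q}(v_*)$. By fact (iv) of
Sect.~\ref{sect_vol}, $\lct(\fc_r)\le2/r$. The ideal $\fc_r$ contains
$\fm^L$, and contains every $f_i$ with $a_i+b_i\ge r+1$. Apply
Lemma~\ref{lem_colength} to $\fc_r$ with $r=\lfloor2y\rfloor-1$. We
obtain
$$\#\{i:a_i+b_i<2y\}\ge\nu y^n-o(N)$$
uniformly for $0\le y\le\rho$, bounded values of $y$ being covered by
the error term. Integration gives
\begin{equation}\label{middle}
\sum_i(2\rho-a_i-b_i)_+\ge\frac{2Nu}{n+1}-o(Nu).
\end{equation}
By (\ref{ends}) and (\ref{middle}),
$$\sum_i\big[(\rho-a_i)_++(\rho-b_i)_+-(2\rho-a_i-b_i)_+\big]
\le o(Nu).$$
Every summand is nonnegative. Fix $\theta\in(0,1)$. If
$a_i<(1-\theta)\rho$ and $b_i\ge(1+\theta)\rho$, then the summand
equals $\min(\rho-a_i,\,b_i-\rho)\ge\theta\rho$. So there are only
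$o(N)$ such indices. Consequently,
\begin{eqnarray*}
\ell\big(\fa_\rho(v)+\fa_u(v_*)\big)
&=&\#\{i:a_i<\rho,\ b_i<u\}\\
&\ge&\#\{i:a_i<(1-\theta)\rho\}\\
&&-\,\#\{i:u\le b_i<(1+\theta)\rho\}-o(N)\\
&\ge&\big((1-\theta)^n-(1+\theta)^n+1\big)N-o(N),
\end{eqnarray*}
where the last step uses Lemma~\ref{lem_colength} again. Let
$\theta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_shape}]
Rescale $w=w_N$ as in the proof of Theorem~\ref{thm_rate}, and take
the approximation $I''$ constructed there. By hypothesis and
Theorem~\ref{thm_rate}, $\delta=(1+o(1))\sigma_NA(w)$. So (\ref{bd})
gives $b=o(\sigma_N)$ and $d=o(A(w))$. Apply
Proposition~\ref{prop_key} to $I''$. By (c), (b) and (a), in this
order,
\begin{eqnarray*}
\sum_j\int_0^{s_j}\big(N-\ell(\fa_y(v_j))\big)dy
&\ge&N\Big(\sum_js_j-\ell(I'')\Big)\\
&\ge&N\big(\delta-2b(A(w)+d)\big)\\
&\ge&(1-o(1))\,N\sigma_N\sum_jA(v_j).
\end{eqnarray*}
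By Lemma~\ref{lem_sigma}, there is an index $j$ for which
$v=v_j/A(v_j)$ and $\rho=s_j/A(v_j)$ satisfy (\ref{near}). By (d),
$\fz\subset\fa_\rho(v)$. So Lemma~\ref{lem_stable} shows that
$$\ell\big(\fz+\fa_{u_N}(v_*)\big)\ge N-o(N).$$
This is the assertion for the generic point of the center of $w$. The
length of $Z\cap B_N$ is an upper semicontinuous function of
$Z\in\Hilb^N(X)$, so the same bound holds on the whole center.
\end{proof}

\begin{corollary}\label{cor_recover}
Let $Z_N$ be as in Theorem~\ref{thm_shape}, let $0\ne f\in R$, and let
$\theta>0$. Then
$$\lim_{N\to\infty}\frac1N\dim
\big(f^{\lfloor\theta u_N\rfloor}\mathcal O_{Z_N}\big)
=\big(1-\theta\,v_*(f)\big)_+^n.$$
In particular, the sequence $Z_N$ determines $v_*$.
\end{corollary}
\begin{proof}
Both $\mathcal O_{Z_N}$ and $\mathcal O_{B_N}$ surject onto
$\mathcal O_{Z_N\cap B_N}$ with kernels of dimension $o(N)$. So we may
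replace $Z_N$ by $B_N$. Finally,
$f^r\mathcal O_{B_N}\cong R/\fa_{u_N-rv_*(f)}(v_*)$.
\end{proof}

\section{\bf Torus actions and Fano cones}
\label{sect_torus}

In this last section, $(X,\Delta,\xi)$ is a log Fano cone. Thus
a torus $T$ acts on the klt pair $(X,\Delta)$, the vertex $x$ lies in
every orbit closure, and the real one-parameter direction $\xi$ has
positive weights on $\fm$. It defines a valuation ${\rm wt}_\xi$
centered at $x$, and $A(\xi)=A({\rm wt}_\xi)$. By \cite{LX},
$(X,\Delta,\xi)$ is K-semistable if and only if ${\rm wt}_\xi$
minimizes the normalized volume.

\begin{proof}[Proof of Corollary~\ref{cor_cone}]
We have $\lambda_1+\dots+\lambda_N=S_N({\rm wt}_\xi)$. By
(\ref{S_asymp}) and Theorem~\ref{thm_volume},
$$\lim_{N\to\infty}\frac{c_N\,(\lambda_1+\dots+\lambda_N)}{N\,A(\xi)}
=\Big(\frac{\hvol(x,X,\Delta)}
{A(\xi)^n\vol({\rm wt}_\xi)}\Big)^{1/n}.$$
This equals $1$ exactly when ${\rm wt}_\xi$ is a minimizer.
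\end{proof}

\begin{corollary}\label{cor_SE}
Let $\Delta=0$, and let $X$ be a Ricci-flat K\"ahler cone over
a Sasaki-Einstein manifold $M$, possibly irregular. Then
$$\frac{{\rm Vol}(M)}{{\rm Vol}(S^{2n-1})}
=\frac{n!}{(n+1)^n}\lim_{N\to\infty}N\,c_N^{\,n}.$$
\end{corollary}
\begin{proof}
The cone is K-semistable \cite{CS}, and the left-hand side equals
$\hvol(x,X,0)/n^n$ \cite{MSY, LX}. Apply Theorem~\ref{thm_volume}.
\end{proof}

For example, let $X$ be the anticanonical cone over the blow-up of
$\mathbb P^2$ at a point. Its link is the irregular manifold
$Y^{2,1}$, of volume $(46+13\sqrt{13})\pi^3/324$ \cite{MS}. So the
rational numbers $Nc_N^3$, which are defined without reference to
a Reeb vector, converge to $8(46+13\sqrt{13})/243$.

Finally, suppose that $(X,\Delta)$ is toric, so that $R=\C[\Sigma]$
for a saturated affine semigroup $\Sigma$. By uniqueness, $v_*$ is
$T$-invariant. Hence $v_*={\rm wt}_{\xi_*}$ for a Reeb vector $\xi_*$.
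A $T$-fixed point of $\Hilb^N(X)$ is given by a monomial ideal, and we
identify it with the set $\Pi\subset\Sigma$ of the $N$ monomials
outside that ideal. For $X=\C^n$ these sets are the Young diagrams of
size $N$ in $\mathbb Z_{\ge0}^n$.

\begin{corollary}\label{cor_toric}
In the toric case, the valuations $w_N$ in Theorem~\ref{thm_shape} can
be chosen invariant under the diagonal action of $T$. Their centers in
$\Hilb^N(X)$ then contain $T$-fixed points. Every such fixed point
$\Pi_N$ differs from
$\{\mu\in\Sigma:\langle\xi_*,\mu\rangle<u_N\}$ in $o(N)$ elements.
\end{corollary}
\begin{proof}
Let $\mathfrak M$ be the ideal of $(x,\dots,x)$. By (\ref{c_inf}),
$\lct(J_N+\mathfrak M^r)$ tends to $c_N$ as $r\to\infty$. This
threshold is computed by a divisor on a $T$-equivariant log
resolution. The divisor is centered at $(x,\dots,x)$, and it is
$T$-invariant because $T$ is connected. Taking $r$ large gives $w_N$.
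Its center in $\Hilb^N(X)$ is projective and $T$-invariant, so it
contains a fixed point by Borel's theorem. The last assertion is
Theorem~\ref{thm_shape} for monomial ideals.
\end{proof}

\end{document}
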